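\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\M}{\mathfrak M}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\title{\textbf{Progressions with prescribed gaps\\ in dense sets of lattice points}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k\ge\ell\ge2$ and $d\ge C_\ell k$, where $C_\ell$ depends only on
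$\ell$. We prove that a subset of $\Z^d$ of positive upper Banach density
contains, for every sufficiently large integer $\lambda$, an $\ell$-term
arithmetic progression whose common difference satisfies
$|y_1|^k+\cdots+|y_d|^k=q^k\lambda$. The integer $q$ depends on the set
only through its density. The conclusion is false when $k<\ell$ and when
$d<k$, so the range of degrees is exact and the dimension has the right
order in $k$. The theorem extends to corners and to any $\ell$ commuting
actions of $\Z^d$. Its analytic part is a mean value estimate, at an order
linear in $k$, for a seminorm built from Gowers norms. This gives large
subsets of Fermat spheres that are almost invariant under translation when
tested against multiple correlations.
\end{abstract}

{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

For $y\in\Z^d$ write $|y|_k^k=|y_1|^k+\cdots+|y_d|^k$. Given integers
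$\ell\ge2$ and $k\ge1$, let $D_\ell(k)$ be the least $d_0$ with the
following property. If $d\ge d_0$ and $A\subset\Z^d$ has positive upper
Banach density, then there is $q\in\N$ such that, for every sufficiently
large integer $\lambda$, the set $A$ contains a progression
\[
 x,\ x+y,\ \ldots,\ x+(\ell-1)y\qquad\text{with}\qquad |y|_k^k=q^k\lambda .
\]
Put $D_\ell(k)=\infty$ if there is no such $d_0$. Sublattices show that a
factor like $q^k$ is needed. For $A=\Z^d$ the requirement is a form of
Waring's problem, and without the condition on the length of $y$ it is
Szemer\'edi's theorem.

Furstenberg, Katznelson and Weiss \cite{FKW} showed that a dense measurable
subset of the plane realizes every large distance. Magyar \cite{Mag} found
the lattice counterpart, which in our notation gives $D_2(2)\le5$. Bourgain
\cite{Bo86} observed that three collinear points behave differently, because
of the parallelogram law. Cook, Magyar and Pramanik \cite{CMP} removed this
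obstruction by changing the norm. They proved that dense subsets of $\R^d$
contain three-term progressions with gaps of every large $p$-norm, when
$1<p<\infty$, $p\ne2$ and $d$ is large. Durcik, Kova\v c and Rimani\'c
\cite{DKR} extended this to corners, and Durcik and Kova\v c \cite{DK}
obtained an interval of gaps for longer progressions in the unit cube. The
closest discrete result is that of Cook and Magyar \cite{CM}, who found
progressions in dense subsets of $\mathbb F_p^n$ with common difference on a
level set of a polynomial. We are not aware of an earlier proof that
$D_\ell(k)$ is finite for any $\ell\ge3$. Even for two points, the Fourier
analysis of the full lattice sphere of degree $k$ in \cite{ACHK} needs a
dimension of order $k^2$.

\begin{theorem}\label{thm:main}
For each $\ell\ge2$ there is a constant $C_\ell$ such that
\[
 k\le D_\ell(k)\le C_\ell k\qquad(k\ge\ell).
\]
For $1\le k<\ell$ one has $D_\ell(k)=\infty$.
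\end{theorem}

The upper bound is a case of a recurrence theorem. By a \emph{system} we
mean a probability space $(X,\mu)$ with $\ell$ measure-preserving actions
$T_1,\ldots,T_\ell$ of $\Z^d$ that commute with one another.

\begin{theorem}\label{thm:rec}
Let $k\ge\ell\ge2$, $d\ge C_\ell k$ and $\delta>0$. There are $q\in\N$ and
$c>0$, depending only on $\ell,k,d,\delta$, with the following property. For
every system, every $A\subset X$ with $\mu(A)\ge\delta$, and every
sufficiently large integer $\lambda$, at least $c\lambda^{d/k-1}$ vectors
$y\in\N^d$ satisfy
\[
 |y|_k^k=q^k\lambda,\qquad
 \mu\bigl(T_1^{-y}A\cap\cdots\cap T_\ell^{-y}A\bigr)\ge c .
\]
\end{theorem}

For example, if $k\ge3$ and $d\ge C_3k$, then a dense subset of
$\Z^d\times\Z^d$ contains a corner $(x,x')$, $(x+y,x')$, $(x,x'+y)$ with
$|y|_k^k=q^k\lambda$ for all large $\lambda$. The threshold for $\lambda$
depends on the set. We have not optimized $C_\ell$, and we do not know
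whether it can be taken independent of $\ell$.

A \emph{correlation sequence} is a function on $\Z^d$ of the form
\[
 \psi(y)=\int_X f_1(T_1^yx)\cdots f_\ell(T_\ell^yx)\dd\mu(x),
 \qquad |f_j|\le1,
\]
arising from some system. The arithmetic content of the paper is that such a
sequence cannot distinguish a suitable part of a Fermat sphere from its
translates.

\begin{theorem}\label{thm:inv}
Let $k\ge\ell\ge2$ and $d\ge C_\ell k$. For each large integer $\lambda$
there is a set $\cS_\lambda\subset\{y\in\N^d:|y|_k^k=\lambda\}$ with
$|\cS_\lambda|\gg\lambda^{d/k-1}$ for which the following holds. Given
$\eps>0$, there is $Q\in\N$ such that every fixed $s\in Q\Z^d$ with
nonnegative coordinates satisfies
\[
 \limsup_{\lambda\to\infty}\ \sup_\psi\
 \bigl|\E_{y\in\cS_\lambda}\bigl(\psi(y+s)-\psi(y)\bigr)\bigr|\le\eps ,
\]
where $\psi$ runs over all correlation sequences.
\end{theorem}

As in \cite{CM,CMP}, Cauchy's inequality controls the correlations by Gowers
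norms. Weyl's inequality for these norms would give Theorem~\ref{thm:inv} in
a dimension of order $k^3$. To reach order $k$ we use the method of factors
and fibres, by which Chow and Dietmann \cite{CD} proved $G(k)\ll k$ in
Waring's problem. The prime intervals, the reduction of degree on residue
classes, the count of large values on a fibre and the inclusion--exclusion
step come from their paper. We take the unrestricted cofactor and the form of
the recursion on moments from Davidson \cite[\S\S2 and 4]{Dav}.

That method splits a Weyl sum according to a divisor $m$ of the variable,
and it needs the piece belonging to $m$ to have weight $1/m$. The Gowers norm
gives the multiples of $m$ the larger weight $m^{-(\ell+1)/2^\ell}$. In
Section~\ref{sec:norm} we therefore introduce a seminorm which has the right
behaviour under dilation and still controls correlations.
Sections~\ref{sec:phases} and \ref{sec:marks} treat the two kinds of
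coordinates used in $\cS_\lambda$. Sections~\ref{sec:fibres} and
\ref{sec:order} prove the mean value estimate for the seminorm, and
Section~\ref{sec:sphere} deduces Theorem~\ref{thm:inv}. In the last section
the density Hales--Jewett theorem turns almost invariance into recurrence.

\section{Correlations and a dilation seminorm}\label{sec:norm}

Write $\e(t)=\exp(2\pi it)$ and $\T=\R/\Z$. Throughout, $k\ge\ell\ge2$ unless
the contrary is stated, and $P$ is large. Implied constants may depend on
$\ell,k,d$ and on an exponent $\eps$ where one appears. A subscript $\ell$
means that the constant depends on $\ell$ alone.

Let $\mathcal C$ denote complex conjugation. For a finitely supported
$u:\Z\to\mathbb C$, a polynomial $g$, and $h\in\Z^\ell$, put
\[
 \Delta_hu(n)=\prod_{\omega\in\{0,1\}^\ell}
   \mathcal C^{\ell-|\omega|}u(n+\omega\cdot h),\qquad
 \partial_hg(n)=\sum_{\omega\in\{0,1\}^\ell}
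   (-1)^{\ell-|\omega|}g(n+\omega\cdot h).
\]
For real $Y\ge1$ define
\[
 \|u\|_Y=\Bigl(Y^{-\ell-1}\sum_{n\in\Z}\sum_{h\in\Z^\ell}
          \Delta_hu(n)\Bigr)^{1/2^\ell}.
\]
If $N\in\N$ and $u$ is supported on an interval of at most $N/2$ integers,
then $\|u\|_N$ is the Gowers norm of $u$ in $U^\ell(\Z/N\Z)$. Hence
$\|\cdot\|_Y$ is a norm and satisfies the Gowers--Cauchy--Schwarz inequality
\cite[\S3]{Gow}. It is unchanged by translation and by multiplication by
$\e(\theta n)$. If $|u|\le1$ and $u$ is supported on $[1,Y]$, then
$\|u\|_Y\le1$.

Fix the residues of $n$ and $h$ modulo $B$ and apply the
Gowers--Cauchy--Schwarz inequality to the remaining sum. This gives
\begin{equation}\label{eq:restrict}
 \|u\|_Y\le\max_{n_0\in\Z}\|u(n_0+B\,\cdot)\|_{Y/B}
 \qquad(B\in\N,\ B\le Y).
\end{equation}
The same argument applies on $\Z/N\Z$ when $B\mid N$.

For $m\in\N$ let $V_mu(n)$ equal $u(n/m)$ when $m\mid n$ and zero otherwise.
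If $u$ is finitely supported on $\N$, define
\[
 \cN(u)=\inf\sum_jY_j\|u_j\|_{Y_j},
\]
where the infimum is over all finite decompositions $u=\sum_jV_{m_j}u_j$ with
$u_j$ supported on $[1,Y_j]$. This is a seminorm, and
\begin{equation}\label{eq:N}
 \cN(V_mu)\le\cN(u),\qquad \cN(u)\le\sum_n|u(n)|,\qquad
 \cN(u)\le Y\|u\|_Y\quad(\operatorname{supp}u\subset[1,Y]).
\end{equation}
For the second inequality, write each point mass as a dilate of the point
mass at $1$. A seminorm is continuous on every finite-dimensional space, so
the functions of $\alpha$ formed from $\cN$ below are continuous.

The class of correlation sequences is closed under the maps $y\mapsto y+s$
and $y\mapsto(m_1y_1,\ldots,m_dy_d)$. The first changes the functions $f_j$
and the second changes the actions.

\begin{lemma}\label{lem:vn}
If $u_1,\ldots,u_d$ are finitely supported on $\N$ and $\psi$ is a
correlation sequence, then
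\[
 \Bigl|\sum_{y\in\Z^d}u_1(y_1)\cdots u_d(y_d)\psi(y)\Bigr|
 \ll\cN(u_1)\cdots\cN(u_d).
\]
\end{lemma}

\begin{proof}
Insert a decomposition of each $u_i$ and absorb the dilations in $\psi$. It
then suffices to prove the bound $\prod_iY_i\|u_i\|_{Y_i}$ when $u_i$ is
supported on $[1,Y_i]$. Put $u(y)=\prod_iu_i(y_i)$. Let $\mathcal B$ and
$\mathcal B'$ be the sets of lattice points in $\prod_i[1,Y_i]$ and
$\prod_i[-\ell Y_i,Y_i]$. Our sum equals
\[
 |\mathcal B|^{1-\ell}\sum_{z_1\in\mathcal B'}\
 \sum_{z_2,\ldots,z_\ell\in\mathcal B}u(y)\psi(y),
 \qquad y=z_1+\cdots+z_\ell .
\]
In the integral for $\psi(y)$ replace $x$ by $\prod_iT_i^{-z_i}x$. The $j$th
factor becomes
\[
 f_j\Bigl(T_j^{y-z_j}\prod_{i\ne j}T_i^{-z_i}x\Bigr),
\]
which does not depend on $z_j$.

Choose integers $L_i\in[4\ell Y_i,5\ell Y_i]$ and put $G=\prod_i\Z/L_i\Z$.
The box $\prod_i[-\ell Y_i,\ell Y_i]$ contains every $y$ and $z_j$ that
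occurs, and its lattice points inject into $G$. We may therefore regard $u$
as a function on $G$ and sum each $z_j$ over $G$. The restriction on $z_j$ is
absorbed in one of the factors with index different from $j$. For fixed $x$,
we apply Cauchy's inequality $\ell$ times to remove the $\ell$ bounded
factors. The sum is then at most
$|\mathcal B|^{1-\ell}|G|^\ell\|u\|_{U^\ell(G)}$. Finally
$|G|\asymp|\mathcal B|\asymp\prod_iY_i$ and
$\|u\|_{U^\ell(G)}=\prod_i\|u_i\|_{L_i}\le\prod_i\|u_i\|_{Y_i}$.
\end{proof}

\section{Gowers norms of polynomial phases}\label{sec:phases}

We use Weyl's inequality in the following form. Suppose that a real
polynomial $g$ has degree $j\ge2$ and that its leading coefficient lies
within $q^{-2}$ of a reduced fraction $a/q$. Then on any interval of at most
$Y$ integers
\begin{equation}\label{eq:weyl}
 \sum_t\e(g(t))\ll_{j,\eps}
 Y^{1+\eps}\bigl(q^{-1}+Y^{-1}+qY^{-j}\bigr)^{1/(j(j-1))}.
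\end{equation}
This is classical for $j=2$. For $j\ge3$ it is \cite[Theorem 5]{Bo17}, a
consequence of Vinogradov's mean value theorem \cite{BDG}. Shorter intervals
are allowed because the right side increases with $Y$.

For $j\ge\ell$ put $c_j=\sum_\omega(-1)^{\ell-|\omega|}(1+|\omega|)^j$. This
is the $\ell$th forward difference of $x^j$ at $x=1$, so it is a positive
integer.

\begin{lemma}\label{lem:lines}
Let $g$ have degree $j\in[\ell,k]$ and leading coefficient $\theta$, and
suppose that $|c_j\theta-a/q|\le q^{-2}$ with $(a,q)=1$. If $\mathcal J$ is
an interval of at most $Y$ integers, then
\[
 \|1_{\mathcal J}\,\e(g)\|_Y^{2^\ell}
 \ll Y^\eps\bigl(q^{-1}+Y^{-1}+qY^{-j}\bigr)^{1/(j(j-1))}.
\]
\end{lemma}

\begin{proof}
We may assume $\mathcal J\subset[1,Y]$. We must sum $\e(\partial_hg(n))$ over
the lattice points $(n,h)$ of a convex subset of $[-Y,Y]^{\ell+1}$. These lie
on $O(Y^\ell)$ lines in the direction $(1,\ldots,1)$, and on each line they
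form a run of at most $Y$ consecutive points. Along such a line
$\partial_hg(n)$ is a polynomial of degree $j$ with leading coefficient
$c_j\theta$. Apply \eqref{eq:weyl} on each line.
\end{proof}

Put $\phi(\alpha)=\|1_{[1,P]}(n)\e(\alpha n^k)\|_P$. For $\alpha=a/q+\beta$
with $(a,q)=1$ write $H=q(1+P^k|\beta|)$. Let $\M$ be the set of
$\alpha\in\T$ that have such a representation with $H\le P^{1/2}$.

\begin{lemma}\label{lem:plain}
One has $\phi(\alpha)^{2^\ell}\ll H^{-1/(2k)}$ on $\M$, and
$\phi(\alpha)^{2^\ell}\ll P^{-1/(4k^2)}$ off $\M$.
\end{lemma}

\begin{proof}
Let $\alpha\in\M$ and use the same lines. On each of them the phase is
$\alpha\Psi(t)$, where $\Psi\in\Z[t]$ has degree $k$ and leading coefficient
$c_k$, and $\Psi'\ll P^{k-1}$ on the range of summation. Splitting into
classes modulo $q$ and summing by parts gives
\[
 \sum_t\e(\alpha\Psi(t))
 =\frac1q\sum_{t\bmod q}\e(a\Psi(t)/q)\int\e(\beta\Psi(t))\dd t+O(H).
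\]
The common factor of $q$ and the nonconstant coefficients of $a\Psi$ divides
$c_k$. Hua's estimate \cite[Theorem 7.1]{V} therefore bounds the complete sum
by $O(q^{1-1/k+\eps})$. Van der Corput's lemma for the $k$th derivative
bounds the integral by $O(P(1+P^k|\beta|)^{-1/k})$. Since $H\le P/H$, the sum
on each line is $O(PH^{-1/(2k)})$.

Now let $\alpha\notin\M$. Dirichlet's theorem supplies coprime $a',q'$ with
$q'\le P^{k-1/4}$ and $|q'c_k\alpha-a'|\le P^{1/4-k}$. If $q'\le P^{1/4}$,
then the fraction $a'/(c_kq')$ gives $H\le(c_k+1)P^{1/4}$, which is
impossible. Hence $q'>P^{1/4}$, and Lemma~\ref{lem:lines} gives the second
bound.
\end{proof}

\section{Marked integers and their translates}\label{sec:marks}

Put $\gamma=k^{-2}$. Choose distinct positive numbers $a_1,\ldots,a_J$ with
\[
 \max_va_v\le\frac\gamma{8k},\qquad 0<\xi:=1-\sum_va_v<\min_va_v .
\]
It is enough to take $J$ large and each $a_v$ very close to $1/(J+1/2)$. Fix
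$0<\varpi<\xi/2$ so small that the intervals
$(P^{a_v},P^{(1+\varpi)a_v}]$ are disjoint, and let $\cP_v$ be the set of
primes in the $v$th interval. All these parameters depend only on $k$.

For $K\subset\{1,\ldots,J\}$ let $\cD_K$ be the set of products containing
one prime from each $\cP_v$ with $v\in K$. Write $\cD$ when $K$ is the whole
index set. Every member of $\cD$ is at most $P^{1-\xi/2}$. By Mertens'
theorem,
\begin{equation}\label{eq:mertens}
 \sum_{m\in\cD}\frac1m\longrightarrow\rho:=(\log(1+\varpi))^J,
 \qquad \sum_{m\in\cD_K}\frac1m\le1 .
\end{equation}

A \emph{state} is a pair $(I,Y)$ with $I\subset\{1,\ldots,J\}$ and $Y=P/m_0$,
where $m_0$ has one prime from each $\cP_v$ with $v\notin I$ and no other
factor. Let $w_{I,Y}$ be the indicator of the positive integers $n\le Y$ that
have a prime factor in $\cP_v$ for every $v\in I$. We have
\begin{equation}\label{eq:Y}
 \log_PY\le\xi+\sum_{v\in I}a_v .
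\end{equation}
Thus, after one prime is removed from $n$ for each $v\in I$, the cofactor is
at most $P^\xi$ and has no prime factor in any $\cP_v$. It follows that for
$K\subset I$ and $m\in\cD_K$,
\begin{equation}\label{eq:factor}
 w_{I,Y}(n)1_{m\mid n}=V_mw_{I\setminus K,Y/m}(n),\qquad
 w_{I,Y}=\sum_{m\in\cD_K}V_mw_{I\setminus K,Y/m}.
\end{equation}
Write $w$ for the indicator belonging to the full index set and $Y=P$. We
call the integers in its support \emph{marked}.

For fixed $R\in\N$ let $\cK(R)$ be the union of the arcs $\alpha=a/q+\beta$
with $q\le R$, $(a,q)=1$ and $|\beta|\le RP^{-k}$. Put
$S(q,a)=\sum_{n=1}^q\e(an^k/q)$. On these arcs
\begin{equation}\label{eq:core}
 \sum_nw(n)\e(\alpha n^k)
 =\rho\,\frac{S(q,a)}q\int_0^P\e(\beta x^k)\dd x+o(P).
\end{equation}
To see this, write $n=mt$ with $m\in\cD$ and $t\le P/m$. Since $(m,q)=1$, the
sum over $t$ is $(mq)^{-1}S(q,a)\int_0^P\e(\beta x^k)\dd x+O_R(1)$. Now use
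\eqref{eq:mertens} and $|\cD|\le P^{1-\xi/2}$. The sum over all $n\le P$
satisfies \eqref{eq:core} with $1$ in place of $\rho$.

We also need the structure theorem of Frantzikinakis and Host
\cite[Theorem 1.1]{FH}. For each $\eps>0$ it provides integers $Q_0,R_0$ such
that, for all $N$ large in terms of $\ell$ and $\eps$, every multiplicative
function with $|f|\le1$ can be written on $[1,N]$ as
$f=f_{\rm st}+f_{\rm un}$, where
\[
 |f_{\rm st}|\le1,\qquad
 |f_{\rm st}(n+Q_0)-f_{\rm st}(n)|\le R_0/N\quad(n\le N-Q_0),\qquad
 \|f_{\rm un}\|_{U^\ell(\Z/N\Z)}\le\eps .
\]

\begin{lemma}\label{lem:shift}
For each $\eta>0$ there is $Q_0\in\N$ such that, for every fixed nonnegative
multiple $s$ of $Q_0$, one has $\|w(\cdot-s)-w\|_P\le\eta$ for all large $P$.
\end{lemma}

\begin{proof}
Let $g_v$ be the indicator of the integers with no prime factor in $\cP_v$,
and put $N=\lfloor P\rfloor$. On $[1,N]$ we have $w=\prod_v(1-g_v)$. This is a
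signed sum of $2^J$ completely multiplicative functions with values $0$ and
$1$. Decompose each of them as above, and extend both parts by zero outside
$[1,N]$. The difference $f_{\rm st}(\cdot-s)-f_{\rm st}$ is $O(sR_0/N)$
except at $2s$ points, where it is bounded. Its norm is therefore $o(1)$.

To bound $\|f_{\rm un}\|_N$, split $[1,N]$ into three intervals of at most
$N/2$ integers. The restriction to each can be measured in
$U^\ell(\Z/N\Z)$. For $0<\theta<1$, smooth the indicator of the interval by
averaging over $\lceil\theta N\rceil$ consecutive translates. This changes it
at $O(\theta N)$ points, and the Fourier coefficients of the result have
absolute sum $O(1/\theta)$. Hence
$\|f_{\rm un}\|_N\ll\eps/\theta+\theta^{1/2^\ell}$. The translate of
$f_{\rm un}$ has the same norm. Take $\theta=\eps^{1/2}$ and choose $\eps$
small in terms of $\eta$ and $J$.
\end{proof}

\section{Rational phases and large values on a fibre}\label{sec:fibres}

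In this section and the next we assume $k\ge k_0(\ell)$, where $k_0(\ell)$ is
so large that
\begin{equation}\label{eq:k0}
 4j(j+1)M\le k\qquad\text{whenever}\quad
 1\le M\le(3\log k)^2,\quad j=\lceil4M\rceil+\ell .
\end{equation}
Fix $M$ in this range. Let $P^\gamma\le Y\le P$, and let $m$ belong to some
$\cD_K$ and satisfy $m^k\le Y^M$. In particular $m\le Y^{1/4}$. The integer
$m$ has at most $J$ prime factors, and each exceeds any given constant when
$P$ is large. Put
\[
 \nu=\frac1{(\ell+1)(2\ell+1)},\qquad \sigma=\frac1{4(\ell+5)^3M^3}.
\]

\begin{lemma}\label{lem:gram}
Let $q\mid m^k$ and $(a,q)=1$. Let $u(n)=\e(an^k/q)$ when $1\le n\le Y$ and
$(n,m)=1$, and let $u(n)=0$ otherwise. Then
$\|u\|_Y^{2^\ell}\ll q^{-\nu}+Y^{-\sigma}$.
\end{lemma}

\begin{proof}
Suppose first that $q>Y^{1/2}$. With $j$ as in \eqref{eq:k0} put
\[
 B=\prod_{p\mid m}p^{b_p},\qquad
 b_p=\max\{1,\lceil v_p(q)/(j+1)\rceil\}.
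\]
Since $q^{1/(j+1)}\le Y^{1/4}$, we have $B\le mq^{1/(j+1)}\le Y^{1/2}$. The
function $u$ vanishes on a class $n_0+B\Z$ unless $(n_0,m)=1$. On such a
class expand $a(n_0+Bt)^k/q$ in powers of $t$. The terms of degree above $j$
have integer coefficients and may be dropped. The coefficient of $t^j$ has
exact denominator
\[
 q_j=\prod_{p\mid m}p^{\max\{0,v_p(q)-jb_p\}},
\]
and so does its multiple by $c_j$. By \eqref{eq:k0},
\[
 Y^{1/(4(j+1))}\le q^{1/(j+1)}m^{-j}\le q_j\le q^{1/(j+1)}\le Y^{1/4}.
\]
The variable $t$ runs over an interval of at most $2Y/B$ integers. Thus
\eqref{eq:restrict} and Lemma~\ref{lem:lines} give
$\|u\|_Y^{2^\ell}\ll Y^{\eps-1/(4(j^3-j))}$. As $j\le(\ell+5)M$, this is
$O(Y^{-\sigma})$.

Now suppose that $q\le Y^{1/2}$. Apart from the cutoff, $u$ has period
$L=\operatorname{lcm}(m,q)\le Y^{3/4}$. Tile the convex region of summation
for $(n,h)$ by cubes of side $L$. The cubes meeting its boundary contain
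$O(LY^\ell)$ points. On each of the other cubes the sum factors by the Chinese
remainder theorem, and a prime of $m$ not dividing $q$ contributes a
normalized factor at most one. Hence
\[
 \|u\|_Y^{2^\ell}\ll Y^{-1/4}+\prod_{p^v\Vert q}G_p,\qquad
 G_p=\bigl\|1_{p\nmid n}\,\e(a'n^k/p^v)\bigr\|_{U^\ell(\Z/p^v\Z)}^{2^\ell},
\]
where $a'$ is a unit depending on $p$. We give two bounds for $G_p$.

The leading term of $\partial_hn^k$, as a polynomial in $n$, is
$k(k-1)\cdots(k-\ell+1)h_1\cdots h_\ell\,n^{k-\ell}$, and $k>\ell$ by
\eqref{eq:k0}. The vectors $h$ with $p\mid h_1\cdots h_\ell$ form a proportion
$O(1/p)$ of the total. Fix any other $h$. The unit conditions exclude at most
$2^\ell$ classes of $n$ modulo $p$. If $v=1$, Weil's bound shows that the mean
over $n$ is $O(p^{-1/2})$. If $v\ge2$, average over the translates of $n$ by
multiples of $p^{v-1}$. Only the roots modulo $p$ of the derivative of
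$\partial_hn^k$ survive, and there are fewer than $k$ of them. In both cases
\begin{equation}\label{eq:G1}
 G_p\ll p^{-1/2}.
\end{equation}

Next put $b=\lceil v/(\ell+1)\rceil$ and restrict to a unit class modulo
$p^b$, as in \eqref{eq:restrict}. The phase becomes a polynomial of degree at
most $\ell$, whose coefficient of $t^\ell$ has denominator $p^f$ with
$f=\max\{0,v-\ell b\}$. The $2^\ell$th power of its Gowers norm is the mean
of $\e(a''h_1\cdots h_\ell/p^f)$ for a unit $a''$. Summing over $h_1$ turns
this into the probability that $p^f\mid h_2\cdots h_\ell$, which is at most
$(f+1)^{\ell-1}p^{-f}$. Since $f\le k$, we obtain
\begin{equation}\label{eq:G2}
 G_p\ll p^{\ell-v/(\ell+1)}.
\end{equation}
The geometric mean of \eqref{eq:G1} and \eqref{eq:G2}, with weights
$2\ell/(2\ell+1)$ and $1/(2\ell+1)$, gives $G_p\ll p^{-\nu v}$. Multiplying at
most $J$ such bounds completes the proof.
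\end{proof}

Put
\[
 \kappa=2^{\ell+1}(1+2/\nu)+1,\qquad z=z(M)=\sigma/2^{\ell+2}.
\]
The integer $\kappa$ depends only on $\ell$, and $z\gg_\ell M^{-3}$.

\begin{lemma}\label{lem:fibre}
Let $|u|\le1$, with $u$ supported on the integers in $[1,Y]$ coprime to $m$.
Put $W_a=\|u(n)\e(an^k/m^k)\|_Y$. Then
\[
 \sum_{\substack{a\bmod m^k\\ W_a\ge Y^{-z}/2}}W_a^\kappa\ll1 .
\]
\end{lemma}

\begin{proof}
Let $Y^{-z}/2\le\tau\le1$, and let $\mathcal A$ be the set of residues with
$W_a\ge\tau$. Let $\Omega$ be the set of $(n,h)$ for which all the integers
$n+\omega\cdot h$ lie in $[1,Y]$ and are coprime to $m$. Then
$|\Omega|\le Y^{\ell+1}$ and
\[
 |\mathcal A|\tau^{2^\ell}\le Y^{-\ell-1}\sum_{(n,h)\in\Omega}\Delta_hu(n)
 \sum_{a\in\mathcal A}\e(a\,\partial_hn^k/m^k).
\]
Put $t=\tau^{2^{\ell+1}}$. Cauchy's inequality gives
\[
 |\mathcal A|^2t\le\sum_{a,a'\in\mathcal A}
 Y^{-\ell-1}\sum_{(n,h)\in\Omega}\e\bigl((a-a')\partial_hn^k/m^k\bigr).
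\]
The term belonging to $(a,a')$ is the quantity estimated in
Lemma~\ref{lem:gram}, with $q$ the reduced denominator of $(a-a')/m^k$. It is
at most one, and it is at most $C(q^{-\nu}+Y^{-\sigma})$ for some constant
$C$.

Since $t\gg Y^{-\sigma/2}$, we have $CY^{-\sigma}\le t/4$ for large $P$. The
pairs with $q>(4C/t)^{1/\nu}$ therefore contribute at most
$|\mathcal A|^2t/2$. For each $a$ there are at most $(4C/t)^{2/\nu}$ other
choices of $a'$. It follows that
$|\mathcal A|\ll t^{-1-2/\nu}=\tau^{1-\kappa}$. Now sum over dyadic values of
$\tau$.
\end{proof}

\section{A mean value of linear order}\label{sec:order}

For a state $(I,Y)$ put
\[
 F_{I,Y}(\alpha)=Y^{-1}\cN\bigl(w_{I,Y}(n)\e(\alpha n^k)\bigr),
\]
and write $F$ for the function belonging to $w$. By \eqref{eq:N} these
functions take values in $[0,1]$. Call a pair $(r,E)$ \emph{admissible} if
$r\ge k+2$, $E\ge0$, and uniformly over all states
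\[
 \int_\T F_{I,Y}(\alpha)^r\dd\alpha\ll P^{k\gamma}Y^{E-k}.
\]
The pair $(k+2,k)$ is trivially admissible.

\begin{proposition}\label{prop:step}
If $(r,E)$ is admissible and $1\le M\le(3\log k)^2$, then $(r+\kappa,E')$ is
admissible, where
\[
 E'=E-\min\{\kappa z(M),\ ME/(2k)\}.
\]
\end{proposition}

\begin{proof}
We use induction on $|I|$. If $Y<P^\gamma$, the required bound is at least
one and there is nothing to prove. By \eqref{eq:Y} this covers
$I=\varnothing$.

Suppose that $x=\log_PY\ge\gamma$. Then
$\sum_{v\in I}a_v\ge x-\xi\ge x/2$. Choose a minimal set $K\subset I$ with
$\sum_{v\in K}a_v\ge Mx/(2k)$. This sum is at most $5Mx/(8k)$, so
\begin{equation}\label{eq:mrange}
 Y^{M/(2k)}\le m\le Y^{M/k}\qquad(m\in\cD_K).
\end{equation}
For $K'\subset K$ and $m\in\cD_{K'}$ abbreviate $F_{I\setminus K',Y/m}$ to
$F_m$. Thus $F_1=F_{I,Y}$. For $m\in\cD_K$ put
\[
 W_m(\alpha)=\|w_{I,Y}(n)1_{(n,m)=1}\e(\alpha n^k)\|_Y .
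\]
We have two pointwise inequalities,
\begin{align}
 F_1(\alpha)&\le\sum_{m\in\cD_K}m^{-1}F_m(m^k\alpha),\label{eq:average}\\
 F_1(\alpha)&\le W_m(\alpha)+\sum_{b\mid m,\ b>1}b^{-1}F_b(b^k\alpha)
 \qquad(m\in\cD_K).\label{eq:sieve}
\end{align}
Both follow from \eqref{eq:factor} and \eqref{eq:N}. For the second, first
expand $1_{(n,m)=1}$ by inclusion--exclusion. We divide $\T$ into three
parts.

Where $F_1\le Y^{-z}$, the admissibility of $(r,E)$ bounds the integral of
$F_1^{r+\kappa}$ by $O(P^{k\gamma}Y^{E-\kappa z-k})$.

Next consider the points where $F_1>Y^{-z}$ and $W_m\ge F_1/2$ for every
$m\in\cD_K$. By \eqref{eq:average}, \eqref{eq:mertens} and H\"older's
inequality, at these points
\[
 F_1(\alpha)^{r+\kappa}\le2^\kappa\sum_{m\in\cD_K}m^{-1}F_m(m^k\alpha)^r\,
 W_m(\alpha)^\kappa1_{W_m(\alpha)\ge Y^{-z}/2}.
\]
Integrate the right side over $\T$. In the $m$th term, average first over the
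translates $\alpha+a/m^k$. The factor $F_m(m^k\alpha)$ is unchanged, and
Lemma~\ref{lem:fibre} shows that the last two factors have mean $O(m^{-k})$.
Using \eqref{eq:mertens} and \eqref{eq:mrange}, we find that this part
contributes
\[
 \ll\sum_{m\in\cD_K}m^{-1-k}P^{k\gamma}(Y/m)^{E-k}
 \le P^{k\gamma}Y^{E-k-ME/(2k)}.
\]

At each remaining point some $m\in\cD_K$ has $W_m<F_1/2$. Then
\eqref{eq:sieve} gives $F_1(\alpha)\le2^{J+1}b^{-1}F_b(b^k\alpha)$ for some
$b\in\cD_{K'}$ with $\varnothing\ne K'\subset K$. The state belonging to $b$
has a smaller index set. By the inductive hypothesis this part contributes
\[
 \ll\sum_{b>1}b^{-r-\kappa}P^{k\gamma}(Y/b)^{E'-k}\ll P^{k\gamma}Y^{E'-k},
\]
since $r\ge k+2$. The induction has at most $J$ stages, so the implied
constant is uniform over the states.
\end{proof}

\begin{proposition}\label{prop:mean}
For $k\ge k_0(\ell)$ there is an integer $r\ll_\ell k$ such that
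\[
 \int_\T F(\alpha)^r\dd\alpha\ll P^{2/k-k}.
\]
\end{proposition}

\begin{proof}
Start from $(k+2,k)$ and apply Proposition~\ref{prop:step} until $E\le1/k$.
When $k\exp(-i-1)<E\le k\exp(-i)$ with $i\ge0$ an integer, take $M=(i+1)^2$.
As long as $E>1/k$ we have $i<2\log k$, so this choice is allowed. The step
lowers $E$ by
\[
 \min\{\kappa z(M),ME/(2k)\}
 \gg_\ell\min\{(i+1)^{-6},(i+1)^2\exp(-i)\}
 \gg_\ell(i+1)^2\exp(-i).
\]
Each value of $i$ is therefore used $O_\ell(1+k/(i+1)^2)$ times. In all there
are $O_\ell(k)$ steps, and each raises the order by $\kappa$. Since
$k\gamma=1/k$, the final pair gives the stated bound.
\end{proof}

\section{Almost invariant subsets of Fermat spheres}\label{sec:sphere}

We now prove Theorem~\ref{thm:inv}. For $k\ge k_0(\ell)$ take $r$ from
Proposition~\ref{prop:mean} and suppose that $d\ge r+12\cdot2^\ell k$. For
$\ell\le k<k_0(\ell)$ take $r=0$ and suppose that $d\ge2^{\ell+2}k^2(k+1)$.
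Both conditions follow from $d\ge C_\ell k$ when $C_\ell$ is large enough,
and in both cases $d-r\ge12\cdot2^\ell k$.

Put $P=\lambda^{1/k}$. Let $\cS_\lambda$ consist of the $y\in\N^d$ with
$|y|_k^k=\lambda$ whose first $r$ coordinates are marked. Set $w_i=w$ for
$i\le r$ and $w_i=1_{[1,P]}$ for $i>r$, and put
$u_i(n)=w_i(n)\e(\alpha n^k)$. For a correlation sequence $\psi$,
orthogonality gives
\begin{equation}\label{eq:circle}
 \sum_{y\in\cS_\lambda}\psi(y)=\int_\T Z(\alpha;\psi)\e(-\lambda\alpha)\dd\alpha,
 \qquad Z(\alpha;\psi)=\sum_{y\in\Z^d}\psi(y)\prod_{i=1}^du_i(y_i).
\end{equation}

We claim that for fixed $R$ and large $P$,
\begin{equation}\label{eq:tail}
 \int_{\T\setminus\cK(R)}|Z(\alpha;\psi)|\dd\alpha\ll P^{d-k}/R,
\end{equation}
with a constant independent of $R$ and $\psi$. Lemma~\ref{lem:vn} and
\eqref{eq:N} give $Z\ll P^d\phi^{d-r}F^r$. Off $\M$ we apply
Lemma~\ref{lem:plain}. For $k\ge k_0(\ell)$ it gives
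$\phi^{d-r}\ll P^{-3/k}$, and Proposition~\ref{prop:mean} then bounds this
part of the integral by $O(P^{d-k-1/k})$. For smaller $k$ it gives
$\phi^d\ll P^{-k-1}$ directly. On $\M\setminus\cK(R)$ we have $H>R$ and
$F\le1$, so $Z\ll P^dH^{-6}\le P^dR^{-1}H^{-5}$. The claim follows because
\[
 \sum_{q\ge1}q\int_\R\bigl(q(1+P^k|\beta|)\bigr)^{-5}\dd\beta\ll P^{-k}.
\]

Take $\psi=1$ in \eqref{eq:circle} and use \eqref{eq:core} on $\cK(R)$. We
obtain
\[
 |\cS_\lambda|=\bigl(\rho^r\mathfrak S(\lambda;R)\mathfrak J(R)
                +O(1/R)+o(1)\bigr)P^{d-k},
\]
where
\[
 \mathfrak S(\lambda;R)=\sum_{q\le R}\sum_{\substack{a\bmod q\\(a,q)=1}}
 \Bigl(\frac{S(q,a)}q\Bigr)^d\e(-a\lambda/q),\qquad
 \mathfrak J(R)=\int_{-R}^R\Bigl(\int_0^1\e(tx^k)\dd x\Bigr)^d\e(-t)\dd t .
\]
These are the truncated singular series and singular integral of Waring's
problem. We have $d\ge4k$. By \cite[Chapter 4]{V}, as $R\to\infty$ the series
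converges uniformly in $\lambda$ to a limit bounded below by a positive
constant, and the integral tends to $\Gamma(1+1/k)^d/\Gamma(d/k)$. A large
fixed $R$ thus gives $|\cS_\lambda|\gg P^{d-k}=\lambda^{d/k-1}$.

It remains to compare $\psi$ with its translates. Fix $R$ and $\eta>0$. Take
$Q_0$ from Lemma~\ref{lem:shift} and put $Q=R!\,Q_0$. Let $s\in Q\Z^d$ be
fixed, with nonnegative coordinates. Replacing $\psi$ by $\psi(\cdot+s)$ in
$Z$ has the same effect as replacing each $u_i$ by $u_i(\cdot-s_i)$. Make
these replacements one at a time. Lemma~\ref{lem:vn} and \eqref{eq:N} give
\begin{equation}\label{eq:telescope}
 Z(\alpha;\psi(\cdot+s))-Z(\alpha;\psi)
 \ll P^{d-1}\sum_{i=1}^d\cN\bigl(u_i(\cdot-s_i)-u_i\bigr).
\end{equation}

Let $\alpha=a/q+\beta\in\cK(R)$. Since $q\mid s_i$, we have
$\e(\alpha(n-s_i)^k)=\e(\alpha n^k)+O(Rs_i/P)$ for $1\le n\le2P$. Therefore
\[
 u_i(n-s_i)-u_i(n)=\bigl(w_i(n-s_i)-w_i(n)\bigr)\e(\alpha n^k)+v_i(n),
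 \qquad \sum_n|v_i(n)|\ll Rs_i .
\]
Expand $\e(an^k/q)$ in a finite Fourier series. Multiply $\e(\beta P^kx^k)$
by a fixed smooth cutoff equal to one on $[0,2]$, and apply Fourier inversion
in $x=n/P$. On $[1,2P]$ this writes $\e(\alpha n^k)$ as an integral of linear
phases $\e(\theta n)$ against a measure of total variation $O_R(1)$. Linear
phases do not change the Gowers norm. For $i\le r$, Lemma~\ref{lem:shift} and
\eqref{eq:N} now give
\[
 \cN\bigl(u_i(\cdot-s_i)-u_i\bigr)\ll_R\eta P+s_i .
\]
The same bound holds for $i>r$, since $w_i(\cdot-s_i)-w_i$ is then supported
on at most $2s_i$ points.

The set $\cK(R)$ has measure $O(R^3P^{-k})$. Use \eqref{eq:telescope} on this
set. Off it, apply \eqref{eq:tail} to both $\psi$ and $\psi(\cdot+s)$. After
division by $|\cS_\lambda|$ we have
\[
 \E_{y\in\cS_\lambda}\bigl(\psi(y+s)-\psi(y)\bigr)=O(1/R)+O_R(\eta)+o(1),
\]
uniformly in $\psi$, where the two implied constants do not depend on $s$.
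Choose $R$ large in terms of $\eps$, and then choose $\eta$ small. This
proves Theorem~\ref{thm:inv}.

\section{Recurrence and obstructions}\label{sec:recurrence}

A combinatorial line in $\{1,\ldots,\ell\}^L$ is a set of $\ell$ words
obtained by fixing the letters outside a nonempty set $K$ of positions and
putting one common letter at all positions in $K$. The density Hales--Jewett
theorem of Furstenberg and Katznelson \cite{FK91} provides $L=L(\ell,\delta)$
such that every set of at least $\delta\ell^L/2$ words contains a line. We use
its familiar consequence below, a finite form of their IP Szemer\'edi theorem
\cite{FK85}.

\begin{lemma}\label{lem:ip}
In any system let $\mu(A)\ge\delta$ and
$\psi(y)=\mu(\bigcap_jT_j^{-y}A)$. For all
$y^{(1)},\ldots,y^{(L)}\in\Z^d$ one has
\[
 \sum_{\varnothing\ne K\subset\{1,\ldots,L\}}
 \psi\Bigl(\sum_{i\in K}y^{(i)}\Bigr)\ge\frac\delta{2\ell^L}.
\]
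\end{lemma}

\begin{proof}
To a word $(j_1,\ldots,j_L)$ attach the set of $x$ with
$\prod_iT_{j_i}^{y^{(i)}}x\in A$. Each of these sets has measure at least
$\delta$. The points that lie in at least $\delta\ell^L/2$ of them therefore
have measure at least $\delta/2$. Each such point lies in all the sets along
some line. By invariance of $\mu$, the intersection along a line with moving
positions $K$ has measure $\psi(\sum_{i\in K}y^{(i)})$. There are at most
$\ell^L$ lines for each $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
Put $\eps=2^{-L-3}\ell^{-L}\delta$ and take $Q$ from Theorem~\ref{thm:inv}.
Let $\psi$ be as in Lemma~\ref{lem:ip}. For $1\le i\le L$ the function
$\psi_i(y)=\psi(Q^iy)$ is a correlation sequence. Say that $\lambda$ is
\emph{poor for $i$} if $\E_{y\in\cS_\lambda}\psi_i(y)<\eps$. We claim that for
some $i$ only finitely many $\lambda$ are poor.

Suppose not. Choose $\lambda_L,\lambda_{L-1},\ldots,\lambda_1$ in this order,
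with $\lambda_i$ poor for $i$. When $\lambda_i$ is to be chosen, the vectors
\[
 s=\sum_{j\in K'}Q^{j-i}z_j,\qquad
 K'\subset\{i+1,\ldots,L\},\quad z_j\in\cS_{\lambda_j},
\]
form a fixed finite subset of $Q\Z^d$ and have nonnegative coordinates. By
Theorem~\ref{thm:inv} we may take $\lambda_i$ so large that
$\E_{y\in\cS_{\lambda_i}}\psi_i(y+s)\le3\eps$ for all of them.

Now choose the $z_i\in\cS_{\lambda_i}$ independently and uniformly, and put
$y^{(i)}=Q^iz_i$. If $K$ has least element $i$, then
$\psi(\sum_{j\in K}y^{(j)})=\psi_i(z_i+s)$, where $s$ is one of the vectors
above and is independent of $z_i$. This has expectation at most $3\eps$.
Taking expectations in Lemma~\ref{lem:ip} gives
$\delta/(2\ell^L)\le3\cdot2^L\eps$, contrary to the choice of $\eps$. The claim
follows.

Put $q=Q^L$, and let $i$ be given by the claim. For large $\lambda$ the
integer $\lambda'=Q^{(L-i)k}\lambda$ is not poor for $i$. Since $\psi\le1$, at
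least $\eps|\cS_{\lambda'}|/2\gg\eps\lambda^{d/k-1}$ points
$z\in\cS_{\lambda'}$ have $\psi(Q^iz)\ge\eps/2$. Each vector $y=Q^iz$ satisfies
$|y|_k^k=q^k\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $A\subset\Z^n$ have upper Banach density $\delta>0$. Furstenberg's
correspondence principle \cite{Fur} gives a measure-preserving action
$(U^v)_{v\in\Z^n}$ on a probability space and a set $\widetilde A$ of measure
$\delta$ with the following property. Whenever
$\bigcap_jU^{-v_j}\widetilde A$ has positive measure, $A$ contains a translate
of $\{v_1,\ldots,v_\ell\}$. Given homomorphisms
$\pi_1,\ldots,\pi_\ell:\Z^d\to\Z^n$, apply Theorem~\ref{thm:rec} with
$T_j^y=U^{\pi_j(y)}$. For every large $\lambda$ the set $A$ then contains a
translate of $\{\pi_1(y),\ldots,\pi_\ell(y)\}$ with $|y|_k^k=q^k\lambda$. The
choice $n=d$, $\pi_j(y)=(j-1)y$ gives $D_\ell(k)\le C_\ell k$. The choice of
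$(0,0)$, $(y,0)$ and $(0,y)$ gives the assertion about corners.

If $d<k$, only $O(N^{d/k})$ integers up to $N$ have the form $|y|_k^k$. They
cannot include all large multiples of $q^k$. The property therefore fails for
$A=\Z^d$, and $D_\ell(k)\ge k$.

Finally let $1\le k<\ell$, and let $d$ be arbitrary. We adapt Bourgain's
example \cite{Bo86}. Write $\|t\|_\T$ for the distance from $t$ to the nearest
integer. Fix an irrational $\theta$ and put
\[
 A=\bigl\{x\in\Z^d:\|\theta x_i^k\|_\T<2^{-k-2}/d\ \text{ for }1\le i\le d\bigr\}.
\]
By Weyl's equidistribution theorem $A$ has positive density. An $\ell$-term
progression in $A$ with common difference $y$ has at least $k+1$ terms.
Taking the $k$th difference in each coordinate gives
$\|k!\,\theta y_i^k\|_\T<1/(4d)$, and hence $\|k!\,\theta|y|_k^k\|_\T<1/4$. For
every $q$ there are infinitely many $\lambda$ with
$\|k!\,\theta q^k\lambda\|_\T>1/4$. Thus $D_\ell(k)=\infty$.
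\end{proof}

\end{document}
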